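# A Game of Timing for Online Scheduling with Weighted Completion Times

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper studies a single machine that receives weighted jobs over time and must process each of them without interruption. The scheduler does not know future arrivals and aims to minimize the total weighted completion time. Since 2002, the best competitive ratio of a randomized algorithm has been known to lie between $e/(e-1)\approx1.5820$ and $1.6853$. It is shown here to equal $e/(e-1)$. The choice of a start time is formulated as a game of timing, whose kernel is that of the secrecy game of Yuksel, Liu and Erkip. An equalizing mixed strategy is constructed for a job that inherits a random backlog from the jobs it interrupts, and these strategies are combined into an optimal algorithm. The same proof shows that the integrality gap of the preemptive time-indexed relaxation is exactly $e/(e-1)$.

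## I. Introduction

A machine that cannot interrupt its work takes a risk whenever it starts a job, since a more urgent job may arrive a moment later. Waiting lowers this risk, but wastes time if nothing arrives. The basic model of this conflict is $1|r_j|\sum w_jC_j$, the minimization of total weighted completion time on one machine with release dates.

Without release dates the problem is solved by the ratio rule [2], and with known release dates it has a polynomial time approximation scheme [3]. When jobs are revealed only on arrival, the best deterministic competitive ratio is 2 [4], [5].

Randomization is understood when all weights are equal. Building on the $\alpha$-point method of [6], Chekuri, Motwani, Natarajan and Stein [7] obtained the ratio $e/(e-1)$, and Stougie and Vestjens [8] proved it optimal. For general weights, Goemans [9] obtained the ratio 2. Goemans, Queyranne, Schulz, Skutella and Wang [10] improved it to $1.6853$ using independent $\alpha$-points. They also placed the integrality gap of the underlying relaxation, due to Dyer and Wolsey [11], between $e/(e-1)$ and $1.6853$.

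To our knowledge neither gap has been narrowed since; see [12] for a later account of the online bounds. The scheme of [13] can in principle approximate optimal competitive ratios, but does not identify them. Epstein and Levin [14] proved that the worst ratio between the nonpreemptive and preemptive optima is $e/(e-1)$. That is an offline result, and the preemptive optimum can exceed the value of the relaxation, so it closes neither gap.

In this paper we close both gaps, starting from an idea in secure communication. Yuksel, Liu and Erkip [1] reduce the choice of code rates by a source and a jammer to a game of timing [15] with a sawtooth kernel. They solve it by requiring the expected payoff to have zero derivative, which gives an atom followed by an exponential density. Their kernel is exactly the remaining processing time of a job. We apply their equalization with a positive slope in place of zero. For one job this recovers the exponential distribution of [7], [8]. The new step is to equalize the *total* backlog of a chain of jobs that interrupt one another. The virtual preemptive schedule and its decomposition into blocks are taken from [9], [10].

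Section II describes the model. Section III treats one waiting job and recalls the lower bound. Section IV gives the algorithm and the main theorems. Section V contains a numerical example, and Section VI concludes. The longer proofs are in the appendices.

## II. General System Model

There are $n$ jobs. Job $j$ has release date $r_j\ge0$, length $p_j>0$ and weight $w_j\ge0$, and becomes known at time $r_j$. Its completion time is $C_j$. We write $\mathrm{OPT}$ for the minimum of $\sum_jw_jC_j$ over nonpreemptive schedules. A randomized online algorithm is $\rho$-competitive if $E\sum_jw_jC_j\le\rho\,\mathrm{OPT}$ on every fixed instance, that is, against an oblivious adversary.

Number the jobs by nonincreasing $w_j/p_j$, breaking ties by order of arrival. The *virtual schedule* preemptively processes, at every time, the released and unfinished job of smallest index. It can be maintained online. Let $s_j(t)$ be the processing that $j$ has received in it by time $t$, which we call the *own time* of $j$. Define
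$$M_j=\frac1{p_j}\int t\,ds_j(t),\qquad Z=\sum_jw_j\Big(M_j+\frac{p_j}2\Big).$$
For any numbers $x_j$, and with $w_{n+1}/p_{n+1}=0$,
$$\sum_jw_jx_j=\sum_{l=1}^n\Big(\frac{w_l}{p_l}-\frac{w_{l+1}}{p_{l+1}}\Big)\sum_{j\le l}p_jx_j.\tag{1}$$
The virtual schedule works on $\{1,\dots,l\}$ whenever it can, so it minimizes every sum $\sum_{j\le l}p_jM_j$ over all schedules. In any schedule, $C_j$ is at least the corresponding $M_j+p_j/2$. Hence $Z$ is at most the preemptive optimum, and $Z\le\mathrm{OPT}$. It is proved in [10] that $Z$ is the value of the mean busy time relaxation and, for integer data, of the preemptive time-indexed relaxation.

Let $a_k$ and $b_k$ be the times at which job $k$ starts and ends in the virtual schedule, and call $[a_k,b_k)$ its *window*. Any other job processed in this window has a smaller index, is released after $a_k$, and ends before $k$ resumes. Therefore any two windows are disjoint or nested.

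Job $j$ is an *ancestor* of $k$, and $k$ a *descendant* of $j$, if the window of $j$ strictly contains that of $k$. The set $\mathcal A(k)$ of ancestors of $k$ is a chain, whose innermost member is the *parent* of $k$. For $j\in\mathcal A(k)$, the own time $s_j(t)$ is constant and less than $p_j$ on $[a_k,b_k]$. A job together with its descendants is a *block*. The jobs of a block fill its window without idle time, and each set $\{1,\dots,l\}$ is a disjoint union of blocks.

Throughout we write $x^+=\max(x,0)$ and
$$\theta=\frac1{e-1},\qquad c=1+\theta=\frac e{e-1},\qquad q(v)=\theta(e^v-1),\qquad h(v)=cv-q(v).$$
Then $q'=\theta+q$, $q(1)=1$ and $h'=1-q$. The maximum of $h$ is $h(1)=\theta$.

## III. Problem 1: A Single Job Is Waiting

### A. Game Theoretic Formulation

Suppose the scheduler starts a job of length $p$ at time $S$, and the adversary releases an urgent job at time $t$. The urgent job is delayed by
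$$K_p(S,t)=(S+p-t)^+\,\mathbf 1\{S\le t\}.$$
With $p=1-a$, this is the kernel in [1, Appendix A]. If $S$ has a cumulative distribution function (cdf) $F$ that is differentiable on $(0,p)$, then on this interval
$$\frac{d}{dt}E\,K_p(S,t)=pF'(t)-F(t).\tag{2}$$
In [1] this derivative is set to zero. A $c$-competitive scheduler can afford an expected delay of $\theta t$, so we set it to $\theta$. With $F(0)=0$ this gives $F(t)=q(t/p)$ and $E\,S=\theta p$.

### B. Solution to the Game

This strategy cannot be improved. The result is known, and we include a short proof for completeness.

**Lemma 1** ([8]). *No randomized online algorithm is $\rho$-competitive for $\rho<c$.*

*Proof.* Release a job of unit length and weight at time 0, and let $S$ be its start time if nothing else arrives. Then $E\,S\le\rho-1$. Now add a job of length $\varepsilon$ and weight $1/\varepsilon$ at time $t>0$. Letting $\varepsilon\to0$ gives
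$$E[(S+1-t)^+\mathbf 1\{S<t\}]\le(\rho-1)t.$$
For every $s\ge0$,
$$s+\int_0^1e^{1-t}(s+1-t)^+\mathbf 1\{s<t\}\,dt=\max(s,1).$$
Taking expectations, $1\le(\rho-1)\big(1+\int_0^1te^{1-t}dt\big)=(\rho-1)(e-1)$. ∎

## IV. Problem 2: Jobs Interrupt One Another

If every job waits as in Section III, the waiting times of nested jobs add up. However, an interrupted job may already be running. Its expected remaining time then decreases, and this leaves room to start the new job sooner on the event that the machine is free. The following strategy uses this room.

### A. The Mixed Strategy of One Job

A *state* is a pair $(D,\beta)$, where the *backlog* $D$ is a bounded nonnegative random variable and the *credit* $\beta\ge0$ is a deterministic number. Consider a job of length $p$ that receives this state, and put $G(s)=\Pr(D>s)$. Let $X$ be the absolutely continuous solution on $[0,p]$ of
$$pX'=\theta+\min\{1,X+G\},\qquad X(0)=\beta/p.\tag{3}$$
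It exists and is unique because the right side is Lipschitz in $X$. All derivatives are understood almost everywhere. Define
$$F=\min\{X,1-G\},\qquad z=1-F-G=(1-X-G)^+.$$
Then $F$ is nondecreasing and right-continuous, and
$$pX'=\theta+F+G=c-z.\tag{4}$$
Let $\mathcal T=\{s\in[0,p):z(s)>0\}$, and let $\ell(s)$ be the measure of $\mathcal T\cap[0,s]$. On $\mathcal T$ we have $F=X$. There (4) is the equalizing condition obtained from (2), with an extra term $G$ for the decay of the inherited backlog.

The job draws a variable $S$ as follows. Given $D=d$, choose $U$ uniformly between $\Pr(D<d)$ and $\Pr(D\le d)$. Then $U$ is uniform on $(0,1)$, and $D=\inf\{s\ge0:1-G(s)\ge U\}$ almost surely [16]. Put
$$S=\min\big(\{s\in[0,p):F(s)\ge U\}\cup\{p\}\big).$$
Thus $\Pr(S\le s)=F(s)$ for $s<p$. Since $F\le1-G$, the event $S<p$ implies $D\le S$.

The *idle time charged to the job* up to own time $s\le p$ is
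$$I(s)=(\min\{s,S\}-D)^+.$$
It is the measure of the set of $u<s$ with $D\le u<S$. Hence
$$E\,I(s)=\int_0^sz(u)\,du.\tag{5}$$
The state of the job at own time $s<p$ is defined by
$$D(s)=(D-s)^++(S+p-s)\mathbf 1\{S\le s\},\qquad\beta(s)=p\,(X(s)-F(s)).$$
Checking the cases $S\le s$ and $S>s$ gives the first identity below, and (4) and (5) then give the second:
$$D(s)=D+I(s)+p\mathbf 1\{S\le s\}-s,\qquad E\,D(s)+\beta(s)=E\,D+\beta+\theta s.\tag{6}$$

### B. The Algorithm

The algorithm maintains the virtual schedule and treats each job $k$ as follows.

1. At time $a_k$, job $k$ receives a state $(D_k,\beta_k)$. This is $(0,0)$ if $k$ has no parent. Otherwise it is the state of its parent $j$ at own time $s_j(a_k)$.
2. The job draws $S_k$ as in Section IV-A.
3. At time $T_k=\min\{t\ge a_k:s_k(t)\ge S_k\}$ the job joins a first-in first-out queue. The real machine serves this queue without preemption and without unnecessary idling.

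At most two jobs join the queue at the same instant, one with $S>0$ and one with $S=0$. The former goes first. We write $j\prec k$ if $j$ precedes $k$ in the queue. Two facts follow directly from the definitions:

- **(Q1)** If $j\ne k$ and $b_j\le T_k$, then $j\prec k$.
- **(Q2)** If $j\in\mathcal A(k)$, then $j\prec k$ if and only if $S_j\le s_j(a_k)$.

Summing (6) along the ancestors of $k$, with $s_j=s_j(a_k)$, we obtain
$$D_k=\sum_{j\in\mathcal A(k)}\big(I_j(s_j)+p_j\mathbf 1\{S_j\le s_j\}-s_j\big),\qquad E\,D_k\le\theta\sum_{j\in\mathcal A(k)}s_j.\tag{7}$$

### C. Solution to the Game

We measure how much a state helps a job of length $y>0$ by its *reserve*
$$R(y)=\frac{\beta+E\min\{D,y\}}y=\frac1y\Big(\beta+\int_0^yG(u)\,du\Big).$$
This function is nonincreasing. The next lemma shows that a large reserve reduces idle time, and the one after it shows how waiting builds up the reserve.

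**Lemma 2.** *If a job of length $p$ receives a state with $R(p)\ge q(\varphi)$, where $0\le\varphi\le1$, then $E\,I(p)\le p\,(\theta-h(\varphi))$.*

*Proof.* See Appendix A. ∎

**Lemma 3.** *Let a job of length $p$ receive a state with reserve $R$, and let $R_s$ be the reserve of its state at own time $s<p$. Then*
$$\theta+R_s(y)\ge(1+s/y)\big(\theta+R(y+p)\big)\qquad\text{for }y\ge p,\tag{8}$$
$$R_s(y)\ge R(y+p)+q\Big(\frac{\ell(s)}{y+p}\Big)\qquad\text{for }0<y<p.\tag{9}$$

*Proof.* See Appendix B. ∎

Together they imply that the idle time of a chain of interrupted jobs is repaid by the job that interrupts them.

**Lemma 4.** *Let $j_1,\dots,j_m,k$ be jobs, each the parent of the next, with $m\ge0$. Put $\lambda=p_k+\sum_ip_{j_i}$. Then*
$$\lambda\,E\,I_k(p_k)+p_k\sum_{i=1}^mE\,I_{j_i}\big(s_{j_i}(a_k)\big)\le\theta p_k\lambda.\tag{10}$$
*In particular, $E\,I_k(p_k)\le\theta p_k$ for every job $k$.*

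*Proof.* Let $P_i=\sum_{l\le i}p_{j_l}$ and $\tau_i=\sum_{l\le i}\ell_{j_l}(s_{j_l}(a_k))$, so that $\tau_i\le P_i$. We first show by induction on $i$ that the reserve of $j_i$ at any own time $s<p_{j_i}$ satisfies
$$R_s(y)\ge q\Big(\frac{\tau_{i-1}+\ell_{j_i}(s)}{y+P_i}\Big)\qquad\text{for all }y>0.\tag{11}$$
Write $p=p_{j_i}$, $\ell=\ell_{j_i}(s)$ and $\varphi=\tau_{i-1}/(y+P_i)$. The state received by $j_i$ satisfies $R(y+p)\ge q(\varphi)$. For $i=1$ this holds because $\varphi=0$, and for $i>1$ it is the induction hypothesis.

If $y\ge p$, then (8) and $1+s/y\ge e^{s/(y+s)}$ give
$$\theta+R_s(y)\ge\theta e^{\varphi+s/(y+s)}\ge\theta e^{\varphi+\ell/(y+P_i)},$$
which is (11).

If $y<p$, put $\psi=\ell/(y+p)\in[0,1]$. Since $\varphi\le P_{i-1}/(y+P_i)$, we have $\ell/(y+P_i)\le\psi(1-\varphi)$. By convexity and $e^\psi(1-\psi)\le1$,
$$e^{\varphi+\psi(1-\varphi)}=e^\psi e^{(1-\psi)\varphi}\le e^\psi\big(1+(1-\psi)(e^\varphi-1)\big)\le e^\psi+e^\varphi-1.$$
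So the right side of (11) is at most $q(\varphi)+q(\psi)$, and (11) follows from (9).

Next take an own time $s\in\mathcal T$ of $j_i$. Then $\beta(s)=0$, so as $y\downarrow0$ the reserve $R_s(y)$ tends to $\Pr(D(s)>0)=G(s)+F(s)=1-z(s)$. By (11) and $P_i\le\lambda$,
$$z(s)\le1-q\Big(\frac{\tau_{i-1}+\ell_{j_i}(s)}\lambda\Big).$$
Integrating over $\mathcal T\cap[0,s_{j_i}(a_k)]$, summing over $i$ and using (5), we get
$$\sum_iE\,I_{j_i}\big(s_{j_i}(a_k)\big)\le\int_0^{\tau_m}\big(1-q(v/\lambda)\big)dv=\lambda\,h(\tau_m/\lambda).$$
Finally, the state received by $k$ has $R(p_k)\ge q(\tau_m/\lambda)$, by (11) if $m\geq1$ and trivially if $m=0$. Lemma 2 gives $E\,I_k(p_k)\le p_k(\theta-h(\tau_m/\lambda))$. The two terms containing $h$ cancel in (10). ∎

**Theorem 1.** *On every instance, the algorithm of Section IV-B satisfies*
$$E\sum_jw_jC_j\le\frac e{e-1}\,Z.$$
*Consequently, the optimal randomized competitive ratio for $1|r_j|\sum w_jC_j$ is exactly $e/(e-1)$.*

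*Proof.* See Appendix C. ∎

**Theorem 2.** *The integrality gap $\sup\mathrm{OPT}/Z$ of the mean busy time relaxation, and of the preemptive time-indexed relaxation, is exactly $e/(e-1)$.*

*Proof.* Every outcome of the algorithm is a feasible nonpreemptive schedule, so $\mathrm{OPT}\le cZ$ by Theorem 1. Instances on which $\mathrm{OPT}/Z$ tends to $c$ are given in [10]. ∎

Since $Z$ is at most the preemptive optimum, Theorem 1 also shows that the bound of [14] can be attained online.

### D. Note on the Implementation of the Mixed Strategy

The law of $D_k$ and the number $\beta_k$ depend only on the virtual schedule up to time $a_k$. The realization of $D_k$ depends only on variables drawn earlier. Moreover $T_k\ge a_k\ge r_k$. The algorithm is therefore online and respects the release dates. It keeps track of the distribution of its own backlog by solving one scalar equation (3) per job. We make no claim about the running time of this computation.

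## V. Numerical Results

We illustrate the cancellation in Lemma 4 with two jobs. A job of length 1 is released at time 0. A job of higher priority and length $y\le1-\mu$ is released at time $\mu$. By then the first job has been charged an expected idle time of $h(\mu)$.

The second job sees $G=q(\mu)$ throughout its window. Equation (3) gives $X(s)+G=q(\mu+s/y)$ until this sum reaches 1, so its expected idle time is $y(\theta-h(\mu))$. Each job may be delayed by the idle time of the other. With each delay weighted by the length of the delayed job, the two charges add up to exactly $\theta y\approx0.582y$.

If the second job ignored its state, it would wait $\theta y$ on average. The first job is still waiting with probability $1-q(\mu)$, so the charges would add up to $y$ times the last column below.

| $\mu$ | $q(\mu)$ | $h(\mu)$ | $\theta-h(\mu)$ | $h(\mu)+\theta(1-q(\mu))$ |
|---|---|---|---|---|
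| 0.25 | 0.165 | 0.230 | 0.352 | 0.716 |
| 0.50 | 0.378 | 0.413 | 0.169 | 0.776 |
| 0.75 | 0.650 | 0.536 | 0.046 | 0.740 |

## VI. Conclusion

Online minimization of total weighted completion time on one machine was treated as a nested family of games of timing. Each job equalizes the growth of the expected backlog, including the backlog it inherits. The resulting algorithm is $e/(e-1)$-competitive, so general weights cost a randomized scheduler nothing in competitive ratio. The integrality gap of the preemptive time-indexed relaxation has the same value. Natural next questions are an implementation as fast as that of [10], and the optimal ratio on parallel machines.

## Appendix A: Proof of Lemma 2

Rescale time, together with $D$ and $\beta$, so that $p=1$. Put $\zeta(s)=\int_0^sz$, $\omega=\ell(1)$ and $\nu(s)=s-\ell(s)$. The function $\nu$ is nonnegative and nondecreasing. If $\omega=0$, then $E\,I(1)=0$ and there is nothing to prove, so assume $\omega>0$.

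By (4), $X=\beta+cs-\zeta$. Hence $\zeta'=1-\beta-G-cs+\zeta$ on $\mathcal T$, and $\zeta'=0$ elsewhere. Since $\ell'=\mathbf 1_{\mathcal T}$,
$$\big(\zeta e^{\omega-\ell}\big)'=\mathbf 1_{\mathcal T}\,e^{\omega-\ell}\,(1-c\ell-\beta-G-c\nu).$$
We integrate, using $\int_0^\omega e^{\omega-v}(1-cv)\,dv=h(\omega)$, to obtain
$$E\,I(1)=\zeta(1)=h(\omega)-\beta(e^\omega-1)-\int_{\mathcal T}e^{\omega-\ell}(G+c\nu)\,ds.\tag{12}$$

We claim that for every $d\in[0,1]$,
$$\int_{\mathcal T}e^{\omega-\ell(s)}\big(\mathbf 1\{s<d\}+c\nu(s)\big)ds\ge d\,(e^\omega-1).\tag{13}$$
Let $x=\ell(d)$. The bracket is at least 1 for $s<d$, and at least $\nu(d)=d-x$ for $s\ge d$. After the substitution $v=\ell(s)$, the left side is at least the integral of $e^{\omega-v}$ times the step function equal to 1 on $[0,x)$ and to $d-x$ on $[x,\omega]$. Both factors are nonincreasing. By Chebyshev's integral inequality, this integral is at least
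$$(e^\omega-1)\,\frac{x+(\omega-x)(d-x)}\omega.$$
Since $\omega-x\le1-d$,
$$x+(\omega-x)(d-x)-\omega d=x\big(1-d-(\omega-x)\big)\ge0,$$
which proves (13).

Put $d=\min\{D,1\}$ in (13), take expectations, and substitute in (12). This gives
$$E\,I(1)\le h(\omega)-R(1)(e^\omega-1)\le h(\omega)-q(\varphi)(e^\omega-1)=h(\varphi+\omega)-h(\varphi)\le\theta-h(\varphi).\qquad∎$$

## Appendix B: Proof of Lemma 3

First let $y\ge p$. On the event $S\le s$ we have $D\le s$ and $D(s)\le p\le y$. On its complement $D(s)=(D-s)^+$. In both cases $\min\{D(s),y\}=D(s)-(D-s-y)^+$. By (6),
$$yR_s(y)=\theta s+\beta+E\min\{D,s+y\}=\theta s+(s+y)R(s+y).$$
Adding $\theta y$ to both sides and using $R(s+y)\ge R(p+y)$ gives (8).

Now let $y<p$, and rescale so that $p=1$. Set $F=0$ on the negative axis. For $0\le u<1$,
$$\Pr(D(s)>u)=G(s+u)+F(s)-F(s+u-1).$$
Also $\beta(s)\ge y(X(s)-F(s))$. Therefore
$$R_s(y)\ge\frac1y\int_0^yG(s+u)\,du+\frac1y\int_0^y\big(X(s)-F(s+u-1)\big)du.\tag{14}$$
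Put $\Gamma=\beta+\int_0^sG$. We claim that for $0\le u<1$,
$$X(s)-F(s+u-1)\ge(1-u)\Gamma+q\big((1-u)\ell(s)\big).\tag{15}$$

Let $v=(s+u-1)^+$ and $f=F(s+u-1)$. If $s+u<1$, then $f=0$. Otherwise $f=F(v)$ and $s-v=1-u$. In both cases
$$f\le X(v),\qquad f\le F\text{ on }[v,s],\qquad f\cdot(s-v)=f\cdot(1-u).$$
For $t\in[v,s]$ define $Y(t)=\int_v^t(\theta+F-f)$. By (4),
$$X(t)=X(v)+\int_v^tG+f\cdot(t-v)+Y(t)\ge f+Y(t).\tag{16}$$
On $\mathcal T$ we have $F=X$, and so $Y'\ge\theta+Y$. Elsewhere $Y'\ge\theta$. Thus the derivative of $(\theta+Y(t))e^{\ell(s)-\ell(t)}$ is nonnegative on $\mathcal T$ and at least $\theta$ outside it. With $x=\ell(s)-\ell(v)$, integration over $[v,s]$ gives
$$Y(s)\ge q(x)+\theta(s-v-x).\tag{17}$$
The equality in (16) at $t=s$, together with $X(v)\ge\beta+\int_0^vG$, gives
$$X(s)-f=X(v)-uf+\int_v^sG+Y(s)\ge(1-u)X(v)+\int_v^sG+Y(s)\ge(1-u)\Gamma+Y(s).$$

To prove (15) it remains to show that $Y(s)\ge q((1-u)\ell(s))$. If $x\ge(1-u)\ell(s)$, this follows from (17). Otherwise $v>0$, so $s-v=1-u$ and $\ell(s)\le x+v\le x+u$. Hence
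$$0<(1-u)\ell(s)-x\le u(1-u-x).$$
On $[0,1-u]$ we have $q'\le\theta e^{1-u}$, and $ue^{1-u}\le1$. It follows that
$$q\big((1-u)\ell(s)\big)\le q(x)+\theta(1-u-x)\le Y(s),$$
and (15) is proved.

We average (15) over $u\in[0,y]$. By convexity of $q$ and $1-y/2\ge1/(1+y)$, the second term of (14) is at least
$$\frac\Gamma{1+y}+q\Big(\frac{\ell(s)}{1+y}\Big).$$
Since $G$ is nonincreasing, the first term of (14) is at least the average of $G$ over $[s,1+y]$, and hence at least $\frac1{1+y}\int_s^{1+y}G$. The sum of these two bounds is the right side of (9). ∎

## Appendix C: Proof of Theorem 1

We first bound the completion times for each outcome. Let $L_0(t)$ be the idle time of the virtual schedule before $t$, and define the nondecreasing function
$$L(t)=L_0(t)+\sum_jI_j(s_j(t)).$$
For any job $k$ we have $T_k=L_0(T_k)+\sum_js_j(T_k)$ and $s_k(T_k)=S_k$. Any other job with $s_j(T_k)>0$ either satisfies $b_j\le T_k$ or is an ancestor of $k$. Write $s_j=s_j(a_k)$ for the ancestors. By (Q1), (Q2) and (7),
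$$
\begin{aligned}
T_k-\sum_{j\prec k}p_j&\le L_0(T_k)+S_k+\sum_{j\in\mathcal A(k)}\big(s_j-p_j\mathbf 1\{S_j\le s_j\}\big)\\
&=L_0(T_k)+S_k-D_k+\sum_{j\in\mathcal A(k)}I_j(s_j)\le L(T_k),
\end{aligned}
$$
where the last step uses $S_k-D_k\le I_k(S_k)$. In a first-in first-out queue,
$$C_k=\sum_{j\preceq k}p_j+\max_{i\preceq k}\Big(T_i-\sum_{j\prec i}p_j\Big).$$
Therefore
$$C_k\le\sum_{j\preceq k}p_j+L(T_k).\tag{18}$$

Now fix a block $\mathcal B$ with outermost job $o$, and put
$$a=a_o,\qquad V=\sum_{k\in\mathcal B}p_k,\qquad\Pi=\frac12\Big(V^2+\sum_{k\in\mathcal B}p_k^2\Big).$$
Note that $\Pi$ is the sum of $p_jp_k$ over unordered pairs in $\mathcal B$, including the pairs with $j=k$.

By (Q1) and (Q2), a job $j\notin\mathcal B$ can precede a job of $\mathcal B$ only if $b_j\le a$, or if $j\in\mathcal A(o)$ and $S_j\le s_j(a)$. Let $H$ be $L(a)$ plus the total length of these jobs. Since
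$$a=L_0(a)+\sum_{b_j\le a}p_j+\sum_{j\in\mathcal A(o)}s_j(a),$$
identity (7) gives $H=a+D_o+\sum_{b_j\le a}I_j(p_j)$. By (7) and the last statement of Lemma 4,
$$E\,H\le a+\theta\sum_{j\in\mathcal A(o)}s_j(a)+\theta\sum_{b_j\le a}p_j\le ca.\tag{19}$$
The virtual schedule processes only jobs of $\mathcal B$ in the window of $o$, and is never idle there. Multiplying (18) by $p_k$ and summing over the block therefore gives
$$\sum_{k\in\mathcal B}p_kC_k\le VH+\Pi+\sum_{j,k\in\mathcal B}p_k\,I_j\big(s_j(T_k)\big).\tag{20}$$

We show that the last sum has expectation at most $\theta\Pi$, by splitting its terms into two groups.

*Disjoint windows.* Suppose $b_j\le a_k$. Then $s_j(T_k)=p_j$ and $s_k(T_j)=0$. The two terms of this pair have total expectation $p_kE\,I_j(p_j)\le\theta p_jp_k$.

*Nested or equal windows.* Fix $k$, and collect the diagonal term of $k$ and both terms of every pair $\{j,k\}$ with $j\in\mathcal A(k)\cap\mathcal B$. For these pairs $s_j(T_k)=s_j(a_k)$ and $I_k(s_k(T_j))\le I_k(p_k)$. With $\lambda=p_k+\sum_{j\in\mathcal A(k)\cap\mathcal B}p_j$, the collected terms sum to at most
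$$\lambda I_k(p_k)+p_k\sum_{j\in\mathcal A(k)\cap\mathcal B}I_j\big(s_j(a_k)\big).$$
The ancestors of $k$ in $\mathcal B$ form a chain of successive parents. By Lemma 4, the expectation of this expression is at most
$$\theta p_k\lambda=\theta p_k^2+\theta\sum_{j\in\mathcal A(k)\cap\mathcal B}p_jp_k.$$

Every unordered pair has been counted exactly once, so the total is at most $\theta\Pi$. From (19) and (20),
$$E\sum_{k\in\mathcal B}p_kC_k\le c\,(aV+\Pi)=c\sum_{k\in\mathcal B}p_k\Big(M_k+\frac{p_k}2\Big),$$
where the equality uses $\sum_{k\in\mathcal B}p_kM_k=\int_a^{a+V}t\,dt$.

Each set $\{1,\dots,l\}$ is a disjoint union of blocks, so it satisfies the same inequality. The coefficients in (1) are nonnegative, and hence $E\sum_jw_jC_j\le cZ\le c\,\mathrm{OPT}$. By Lemma 1 no smaller ratio is possible. ∎
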